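\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\defeq}{\mathrel{\mathop:}=}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\LP}{LP}
\DeclareMathOperator{\RP}{RP}
\DeclareMathOperator{\ctr}{ctr}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ff}{\mathbf{f}}
\setlist[enumerate]{label=\textup{(\roman*)},noitemsep}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{problem}[thm]{Problem}
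\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Orthocomplemented continuous geometries and Hilbert space]{Orthocomplemented continuous geometries and the symmetries of Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the continuous unitary representations of the unitary group of a homogeneous orthocomplemented continuous geometry. All of them arise, by a tensor construction, from representations of the bounded coordinates in von Neumann algebras of type $\mathrm{II}_1$. Hence a faithful action of the symmetries on a Hilbert space forces the geometry itself to consist of projections in such an algebra. As a special case, we obtain the analogue of the Kirillov--Olshanski theorem for every $\mathrm{II}_1$ factor. On separable Hilbert spaces no continuity assumption is needed.
\end{abstract}

\maketitle
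\tableofcontents

\section{Introduction}\label{sec:intro}

Birkhoff and von Neumann~\cite{BvN} proposed that the propositions about a quantum system should form a modular lattice, with an orthocomplementation in the role of negation. If such a lattice is complete, then it is a continuous geometry~\cite{Kaplansky}. The projection lattices of $\mathrm{II}_1$ factors are the motivating examples, and a central aim of von Neumann's program was to recover Hilbert space from the abstract geometry. Von Neumann did so in~\cite{vNTransition}, after adding numerical transition probabilities to his axioms. For infinite-dimensional atomic logics, the corresponding reconstruction is provided by Sol\`er's theorem~\cite{Soler}.

Schneider and Thom~\cite{ST} recently approached the relation to Hilbert space through symmetries. Building on~\cite{CT}, they showed that the unit group $\GL(R)$ of a non-discrete irreducible, continuous ring $R$ is \emph{exotic} in the rank topology: all its strongly continuous unitary representations are trivial. See~\cite{Jiang} for further rank completions. Their theorem applies in particular to the ring of operators affiliated with a $\mathrm{II}_1$ factor, so it cannot tell which geometries come from Hilbert space. The group $\GL(R)$, however, disregards negation. We show that the subgroup respecting negation detects Hilbert space exactly.

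An orthocomplementation of the geometry corresponds to an involution on $R$ that is \emph{proper}, meaning that $a^*a=0$ only for $a=0$~\cite{vNBook}. The geometry is then the lattice of \emph{projections} $p=p^*=p^2$ of $R$, on which
\[
 \U(R)\defeq\{u\in R\mid u^*u=uu^*=1\}
\]
acts by conjugation. We equip $\U(R)$ with the metric $(u,v)\mapsto\rk(u-v)$, where $\rk$ is the rank function of $R$. By a \emph{homogeneous continuous $*$-ring} we mean a non-discrete irreducible, continuous ring with a proper involution such that any two projections of equal rank are conjugate under $\U(R)$. Nothing is assumed about the center, about norms, or about spectral decompositions. Homogeneity, on the other hand, cannot be omitted from our results (Remark~\ref{rem:examples}).

Write $a\le b$ if $b-a$ is a finite sum of elements $x^*x$. The \emph{bounded subring} of $R$ is
\[
 R_b\defeq\{a\in R\mid \exists k\in\N\colon\ a^*a\le k\}.
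\]
It contains all projections and all unitaries. A \emph{finite representation} of $R_b$ is a unital, $*$-preserving ring homomorphism $\theta\colon R_b\to\mathcal B(H)$, for a complex Hilbert space $H$, such that the von Neumann algebra $\theta(R_b)''$ is finite. This algebra is then of type $\mathrm{II}_1$ (Lemma~\ref{lem:finite}). Given finite representations $\theta_1,\dots,\theta_n$ on the same space, with commuting ranges, we call
\[
 \U(R)\longrightarrow\U(H),\qquad u\longmapsto\theta_1(u)\cdots\theta_n(u)
\]
a \emph{tensor representation}. We allow $n=0$, which gives the trivial representations.

\begin{thm}\label{thm:main}
Let $R$ be a homogeneous continuous $*$-ring. A unitary representation of $\U(R)$ is continuous if and only if it is contained in a direct sum of tensor representations. Moreover, every unitary representation of $\U(R)$ on a separable Hilbert space is continuous.
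\end{thm}

Thus a representation of the group recovers the addition of the ring, and it produces a trace. This leads to the following reconstruction theorem.

\begin{cor}\label{cor:reconstruction}
Let $R$ be a homogeneous continuous $*$-ring.
\begin{enumerate}
\item The group $\U(R)$ has a non-trivial continuous unitary representation if and only if $R_b$ admits a unital $*$-homomorphism into a non-zero von Neumann algebra of type $\mathrm{II}_1$.
\item The group $\U(R)$ has a faithful continuous unitary representation if and only if there is an injective such homomorphism.
\end{enumerate}
A homomorphism as in \textup{(ii)} embeds the projections of $R$ into those of the von Neumann algebra, preserving order, orthocomplements, dimension, and suprema of orthogonal families.
\end{cor}

If $\theta$ is as in (i) and $\tau$ is a tracial state, then $\tau(\theta(p)\theta(q))/\rk(p)$ is an invariant probability of transition from $p\neq0$ to $q$. So transition probabilities need not be postulated: they exist once the symmetries act continuously and non-trivially on some Hilbert space.

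To our knowledge, the next statement is new even for the hyperfinite factor.

\begin{cor}\label{cor:factor}
Let $M$ be a $\mathrm{II}_1$ factor. For a unitary representation $\pi$ of $\U(M)$, the following are equivalent, and they always hold if $\pi$ acts on a separable space.
\begin{enumerate}
\item $\pi$ is continuous for the rank topology on $\U(M)$.
\item $\pi$ is continuous for the strong topology on $\U(M)$.
\item $\pi$ is contained in a direct sum of representations $u\mapsto\theta_1(u)\cdots\theta_n(u)$, where the $\theta_j$ are commuting normal unital $*$-representations of $M$, each of them linear or conjugate-linear.
\end{enumerate}
\end{cor}

We also obtain a group-theoretic criterion for an $AW^*$-factor to be a von Neumann algebra. Here $\rk(1-u)$ is the dimension of the support of $1-u$.

\begin{cor}\label{cor:aw}
An $AW^*$-factor of type $\mathrm{II}_1$ is a von Neumann algebra if and only if its unitary group, with the rank topology, is not exotic.
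\end{cor}

The model for Corollary~\ref{cor:factor} is the theorem of Kirillov~\cite{Kirillov} and Olshanski~\cite{Olshanski} on the unitary group of $\ell^2$. For $\mathrm{II}_1$ factors, the closest earlier results are the classification of continuous characters by Enomoto and Izumi~\cite{EI}, Nessonov's Schur--Weyl duality~\cite{Nessonov}, and the automatic continuity theorem of Dowerk and Thom~\cite{DT} for homomorphisms into separable SIN groups.

In the case of $\ell^2$, continuity immediately gives vectors fixed by all unitaries supported on the complement of a finite-dimensional subspace. In a continuous geometry it only gives vectors fixed by a \emph{small} corner. We therefore first construct vectors fixed by almost full corners, by an induction in the spirit of the work of Carlen, Carvalho and Loss~\cite{CCL} on the Kac walk. We then count the reflections that act by $-1$ and prove a spectral gap, which yields a vector whose orbit map is polynomial. The representations $\theta_j$ are read off from its leading coefficient. The use of sign changes and of compressions to fixed vectors is inspired by~\cite{Schoenberg,Olshanski,Solecki}. In contrast to~\cite{ST}, no rigidity theorem for arithmetic groups is used.

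The paper has the following structure. Section~\ref{sec:rings} develops the algebra of homogeneous continuous $*$-rings and proves automatic continuity. Section~\ref{sec:fixed} concerns vectors fixed by corner subgroups, and Section~\ref{sec:polynomial} constructs the polynomial vectors. The results above are proved in Section~\ref{sec:proof}, and Section~\ref{sec:question} poses a problem.

\section{Orthocomplemented geometries and their unitary groups}\label{sec:rings}

Throughout, $R$ is a homogeneous continuous $*$-ring and $G\defeq\U(R)$. We use the following standard facts from~\cite{vNBook,Berberian}. The ring $R$ is complete in the rank metric, and its center is a field. Every $x\in R$ has left and right projections $\LP(x)$ and $\RP(x)$, both of rank $\rk(x)$. It also has a relative inverse $x^\dagger\in\RP(x)R\LP(x)$ with $xx^\dagger=\LP(x)$ and $x^\dagger x=\RP(x)$. A projection $p$ has subprojections of every rank in $[0,\rk(p)]$. Rank is countably subadditive on joins and completely additive on orthogonal families.

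For a projection $p$, put
\[
 G_p\defeq\{u\in G\mid u(1-p)=1-p\},\qquad s_p\defeq1-2p.
\]
The $s_p$ are called \emph{reflections}. The groups $G_p$ and $G_q$ commute if $pq=0$, and every $u\in G$ lies in $G_{\RP(1-u)}$. Given a projection $e$, a family $x_1,\dots,x_k\in Re$ is \emph{$e$-orthonormal} if $x_i^*x_j=\delta_{ij}e$. By homogeneity, any orthogonal projections of rank $\rk(e)$ have the form $x_ix_i^*$ for such a family.

We begin with a version of Witt's extension theorem.

\begin{lem}\label{lem:witt}
Let $e,h$ be projections and let $k\rk(e)\le1$. If $x_1,\dots,x_k,y_1,\dots,y_k\in hRe$ satisfy $x_i^*x_j=y_i^*y_j$ for all $i,j$, then there is $u\in G_h$ with $ux_i=y_i$ for all $i$. In particular, subprojections of $h$ of equal rank are conjugate under $G_h$.
\end{lem}

\begin{proof}
Take an $e$-orthonormal family $v_1,\dots,v_k$ and put $x\defeq\sum x_iv_i^*$ and $y\defeq\sum y_iv_i^*$. Then $x^*x=y^*y$, so $w\defeq yx^\dagger\in hRh$ satisfies $w^*w=\LP(x)$. Properness gives $y(1-\RP(x))=0$, that is, $wx=y$. The projections $h-w^*w$ and $h-ww^*$ have equal rank, so some $u'\in G$ conjugates the first to the second. Now $u\defeq w+u'(h-w^*w)+1-h$ is as required. For the last assertion, if $p\le h$ and $vpv^*\le h$ with $v\in G$, apply the first one to $x_1=p$ and $y_1=vp$.
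\end{proof}

We call $a\in R$ a \emph{contraction} if $a^*a\le1$.

\begin{lem}\label{lem:bounded}
The following hold.
\begin{enumerate}
\item The ring $R$ is a $\Q$-algebra, and $x^*x+y^*y=0$ implies $x=y=0$.
\item Let $p,q,h$ be projections with $ph=0$ and $\rk(q)\le\min\{\rk(h),\frac12\}$. For each contraction $a\in pRq$ there is $b\in hRq$ with $(a+b)^*(a+b)=q$.
\item Products and adjoints of contractions are contractions. The set $R_b$ is a $*$-subalgebra of $R$, and it is spanned over $\Q$ by $G$.
\item If $e\ne0$ is a projection, then $eRe$ is a homogeneous continuous $*$-ring and $(eRe)_b=eR_be$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\rk(e)=1/k$ and $z$ is the sum of $k$ $e$-orthonormal elements, then $ke=z^*z\ne0$. So the center has characteristic zero.

Let $\rk(q)\le\frac12$ and $x,y\in Rq$. Choose $u,u'\in G$ with $ux\in qR$ and $u'y\in(1-q)R$. Then $z\defeq ux+u'y$ satisfies $z^*z=x^*x+y^*y$, and $z=0$ only if $x=y=0$. As $1$ is a sum of two projections of rank $\frac12$, this proves (i). By induction, the element $q-a^*a=q(1-a^*a)q$ in (ii) equals $b^*b$ for some $b\in Rq$. Multiplying $b$ on the left by a unitary, we achieve $b\in hRq$. This proves (ii).

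Non-negative rationals are sums of rational squares. Hence the identities
\begin{gather*}
 1-(ab)^*ab=(1-b^*b)+b^*(1-a^*a)b,\qquad 1-aa^*=(1-aa^*)^2+a(1-a^*a)a^*,\\
 (a+b)^*(a+b)+(a-b)^*(a-b)=2a^*a+2b^*b
\end{gather*}
give all of (iii) except the last claim. Let $\rk(e)=\frac12$. By (ii) and Lemma~\ref{lem:witt}, each contraction in $eRe$ has the form $eue$ with $u\in G$. Since $e=\frac12(1-s_e)$, the span of $G$ contains $eR_be$. As $e$ is conjugate to $1-e$, it contains $R_b$.

Finally, $eRe$ is a non-discrete irreducible, continuous ring (see~\cite[Remark~4.8]{BS}), and it is homogeneous by Lemma~\ref{lem:witt}. Any $x\in Re$ can be moved into $eRe$ by a unitary without changing $x^*x$. So the order of $eRe$ is the one inherited from $R$, and (iv) follows.
\end{proof}

\begin{lem}\label{lem:factorization}
If $p,q\le h$ are orthogonal projections of equal rank, then $G_h=G_{h-p}\,G_{p+q}\,G_{h-p}$.
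\end{lem}

\begin{proof}
Let $u\in G_h$. Since $\rk((h-p)up)\le\rk(q)$, there is $w\in G_{h-p}$ with $w(h-p)up\in qR$. Then $wup\in(p+q)R$, so Lemma~\ref{lem:witt} provides $w'\in G_{p+q}$ with $w'wup=p$. Thus $w'wu\in G_{h-p}$.
\end{proof}

We write $\ctr$ for the center-valued trace of a finite von Neumann algebra.

\begin{lem}\label{lem:finite}
A unital $*$-homomorphism $\theta\colon R_b\to\mathcal B(H)$ is a finite representation if and only if its restriction to $G$ is continuous. In that case $M\defeq\theta(R_b)''$ is of type $\mathrm{II}_1$, and $\ctr\theta(p)=\rk(p)1$ for all projections $p\in R$.
\end{lem}

\begin{proof}
Suppose $M$ is finite. By homogeneity, $\ctr\theta(p)$ is a function of $\rk(p)$. This function is additive, positive and normalized, so $\ctr\theta(p)=\rk(p)1$. In particular, $M$ has no summand of type I, and $\theta(p)\to0$ strongly as $\rk(p)\to0$. Continuity follows from $\|\xi-\theta(u)\xi\|\le2\|\theta(\RP(1-u))\xi\|$.

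Conversely, suppose $\theta|_G$ is continuous, and let $\xi\in H$. Since $2p=1-s_p$, the quantity $\omega(\delta)\defeq\sup\{\|\theta(p)\xi\|\mid\rk(p)\le\delta\}$ tends to $0$ with $\delta$. Let $\rk(e)=1/k$. For $x=\theta(a)+i\theta(b)$ we have $\theta(e)x=\theta(e)x\theta(p)$, where $p\defeq\RP(ea)\vee\RP(eb)$. Hence
\[
 \|\theta(e)x\xi\|\le\|x\|\,\omega(2/k).
\]
By Kaplansky's density theorem, this holds for all $x\in M$. Let $z\in M$ be a properly infinite central projection. It is a sum of $k$ projections equivalent to $z\theta(e)$, and is therefore itself equivalent to $z\theta(e)$. Taking for $x$ a partial isometry from $z$ to $z\theta(e)$, we get $\|z\xi\|\le\omega(2/k)$. As $k$ and $\xi$ are arbitrary, $z=0$.
\end{proof}

The next proof follows the method of Rosendal and Solecki~\cite{RS}, which was applied to full groups in~\cite{KT} and to $\GL(R)$ in~\cite{BS}. Its first step uses an infinite product as in Fathi's work~\cite{Fathi}.

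\begin{prop}\label{prop:automatic}
Every unitary representation $\pi$ of $G$ on a separable Hilbert space is continuous.
\end{prop}

\begin{proof}
We first claim that, if $p\le q$ and $\rk(q)=3\rk(p)$, then every $u_0\in G_p$ is a product of twelve reflections in $G_q$. Choose orthogonal $p_j\le q$ with $p_0=p$ and $\rk(p_j)=(2/3)^j\rk(p)$. Suppose $u_j\in G_{p_j}$ is given. By Lemma~\ref{lem:factorization}, $u_j=abc$, where each factor lies in some $G_r$ with $r\le p_j$ and $\rk(r)=\rk(p_{j+1})$. If $a\in G_r$, let $s\in G_{r+p_{j+1}}$ be a reflection exchanging $r$ and $p_{j+1}$. Then $a'\defeq sas\in G_{p_{j+1}}$, and $aa'^{-1}=(asa^{-1})s$ is a product of two reflections. Define $b',c'$ likewise and put $u_{j+1}\defeq c'b'a'$. Then $u_ju_{j+1}^{-1}$ is a product of six reflections in $G_{p_j+p_{j+1}}$. In
\[
 u_0=\prod\nolimits_{j\text{ even}}u_ju_{j+1}^{-1}\cdot\prod\nolimits_{j\text{ odd}}u_ju_{j+1}^{-1},
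\]
each of the two convergent products has orthogonally supported factors, so each is a product of six reflections. This proves the claim.

Fix a vector $\xi$ and $\epsilon>0$, and let $W\defeq\{u\mid\|\pi(u)\xi-\xi\|\le\epsilon\}$. By separability, $G=\bigcup_{j\in\N}g_jW$ for some $g_j\in G$. Choose non-zero orthogonal projections $e_j$ with sum $1$, and let $G'$ be their centralizer in $G$. For some $j$, the map $G'\cap g_jW\to\U(e_jRe_j)$, $u\mapsto ue_j$, is onto: otherwise, the sum of one missing element for each $j$ would lie in no $g_jW$. Hence every element of $\U(e_jRe_j)$ has the form $we_j$ with $w\in G'\cap W^2$.

There are uncountably many commuting projections below a fixed subprojection of $e_j$ of half its rank. Two of the corresponding reflections lie in the same $g_iW$. So $s_q\in W^2$ for some $q\le e_j$ with $0<\rk(q)\le\frac12\rk(e_j)$. Consequently, $s_{q'}\in W^6$ whenever $q'\le e_j$ and $\rk(q')=\rk(q)$. Every reflection in $G_q$ is a product of two commuting reflections of this kind. By the claim, $G_p\subseteq W^{144}$ for some $p\neq0$.

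Suppose $W^{146}$ is not a neighborhood of $1$. Choose $u_i\notin W^{146}$ with $\sum_i\rk(1-u_i)\le\rk(p)$. Then all $g_iu_ig_i^{-1}$ lie in one conjugate $gG_pg^{-1}$. Writing $g=g_iw$ with $w\in W$, we obtain $u_i\in wG_pw^{-1}\subseteq W^{146}$, a contradiction. Thus $\|\pi(u)\xi-\xi\|\le146\epsilon$ for all $u$ near $1$.
\end{proof}

\section{Fixed vectors of corner subgroups}\label{sec:fixed}

In this section and the next, $\pi$ is a continuous unitary representation of $G$ on $H$, and $Q_p$ is the orthogonal projection onto the $G_p$-fixed vectors. Recall that the projection of a vector $\xi$ onto the fixed space of a subgroup $K$ lies in the closed convex hull of $\pi(K)\xi$. In particular, $Q_p\xi\to\xi$ as $\rk(p)\to0$. Our aim is a lower bound for $\|Q_p\xi\|$ when $\rk(p)$ is close to $1$.

\begin{lem}\label{lem:two}
Let $p,r\le h$ be orthogonal projections with $2\rk(p)+\rk(r)\le\rk(h)$. If $\xi$ is fixed by $G_{h-p}$ and $\xi'$ is fixed by $G_{h-r}$, then $\|\xi-Q_h\xi\|\le2\|\xi-\xi'\|$.
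\end{lem}

\begin{proof}
Choose $q\le h-p-r$ with $\rk(q)=\rk(p)$. By Lemma~\ref{lem:factorization}, for each $u\in G_h$ there is $w\in G_{p+q}\subseteq G_{h-r}$ with $\|\pi(u)\xi-\xi\|=\|\pi(w)\xi-\xi\|\le2\|\xi-\xi'\|$.
\end{proof}

\begin{lem}\label{lem:average}
Let $k\ge3$, let $v_1,\dots,v_k\in hR$ be $e$-orthonormal, and put $p_a\defeq v_av_a^*$. Let $\sigma\in\Sym(k)$ act through the element $\sum_av_{\sigma(a)}v_a^*+1-\sum_ap_a$ of $G_h$.
\begin{enumerate}
\item If $\eta$ is fixed by $G_{h-p_1}$ and $\bar\eta$ is its average over $\Sym(k)$, then $\|\bar\eta-Q_h\eta\|\le9\|\eta\|/\sqrt k$.
\item $\|(Q_{h-p_1}-Q_h)(Q_{h-p_2}-Q_h)\|\le81/(k-1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\eta$ be a unit vector fixed by $G_{h-p_1}$. The vector $\eta_a\defeq\pi(\sigma)\eta$, where $\sigma(1)=a$, does not depend on the choice of $\sigma$ and is fixed by $G_{h-p_a}$. By double transitivity, $\langle\eta_a,\eta_b\rangle$ equals one real number $\beta$ for all $a\ne b$.

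(i) Let $j\defeq\lfloor k/3\rfloor\ge k/5$. For a $j$-element set $A$, let $\eta_A$ be the mean of the $\eta_a$ with $a\in A$. If $A$ and $B$ are disjoint, then $\|\eta_A-\eta_B\|^2=2(1-\beta)/j\le4/j$. So Lemma~\ref{lem:two} gives $\|\eta_A-Q_h\eta\|\le4/\sqrt j\le9/\sqrt k$. Now average over $A$.

(ii) Let $P\defeq Q_{h-p_1}-Q_h$ and let $\sigma$ be the transposition of $1$ and $2$. The norm in question is that of the self-adjoint operator $P\pi(\sigma)P$. For a unit vector $\eta\in PH$, part (i) gives $0\le1+(k-1)\beta=k\|\bar\eta\|^2\le81$. Hence $|\langle\pi(\sigma)\eta,\eta\rangle|=|\beta|\le81/(k-1)$.
\end{proof}

Let $[m]\defeq\{1,\dots,m\}$. Given orthogonal projections $e_1,\dots,e_m$ of rank $1/m$ and $I\subseteq[m]$, we write
\[
 e_I\defeq\sum\nolimits_{i\in I}e_i,\qquad Q_I\defeq Q_{e_I},\qquad P_I\defeq Q_{1-e_I}.
\]
Thus $Q_I$ decreases and $P_I$ increases with $I$.

\begin{lem}\label{lem:decay}
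For every unit vector $\xi$ there is $D\ge1$ with the following property. Let $m$ be sufficiently large, let $e_1,\dots,e_m$ be as above, and let $\alpha(s)$ be the mean of $\|P_S\xi\|^2$ over all $s$-element sets $S\subseteq[m]$. Then, for integers $D\le s'\le s\le m/2$,
\[
 \alpha(s)\ge\tfrac12(s/m)^D\qquad\text{and}\qquad\alpha(s')\ge(s'/s)^D\alpha(s).
\]
\end{lem}

\begin{proof}
Let $a_r\defeq\alpha(m-r)$ be the mean of $\|Q_I\xi\|^2$ over $|I|=r$, and put $b_r\defeq a_r-a_{r+1}\ge0$. Fix $1\le r\le m-2$, and let $s\defeq m-r$ and $\kappa_r\defeq81/(r+1)$. Choose an $r$-element set $I$ and distinct $i,j\notin I$ uniformly at random. Put $\Delta_j\defeq Q_I-Q_{I\cup\{j\}}$ and $I'\defeq I\cup\{i,j\}$. Then $\E\|\Delta_j\xi\|^2=b_r$, and
\begin{align*}
 \langle\Delta_i\xi,\Delta_j\xi\rangle={}&\|Q_I\xi\|^2-\|Q_{I\cup\{i\}}\xi\|^2-\|Q_{I\cup\{j\}}\xi\|^2+\|Q_{I'}\xi\|^2\\
 &+\bigl\langle(Q_{I\cup\{i\}}-Q_{I'})\xi,(Q_{I\cup\{j\}}-Q_{I'})\xi\bigr\rangle.
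\end{align*}
By Lemma~\ref{lem:average}(ii) with $h=e_{I'}$ and $k=r+2$, the mean of the last term has modulus at most $\kappa_rb_{r+1}$. Therefore $\E\langle\Delta_i\xi,\Delta_j\xi\rangle\le b_r-(1-\kappa_r)b_{r+1}$. The Cauchy--Schwarz inequality gives
\[
 (sb_r)^2=\Bigl(\E\bigl\langle\textstyle\sum_{j\notin I}\Delta_j\xi,Q_I\xi\bigr\rangle\Bigr)^2\le a_r\bigl(s^2b_r-s(s-1)(1-\kappa_r)b_{r+1}\bigr).
\]
Equivalently, $(1-\kappa_r)(s-1)a_rb_{r+1}\le sb_ra_{r+1}$. In terms of $d_r\defeq(m-r)b_r/a_r$, this says that
\begin{equation}\label{eq:recursion}
 (1-\kappa_r)\,d_{r+1}\le d_r\qquad\text{whenever }a_{r+1}>0.
\end{equation}

Choose $\delta\in(0,\frac14)$ such that $\|Q_p\xi\|^2\ge\frac12$ whenever $\rk(p)\le2\delta$. For large $m$, there is an integer $r_0\in[\delta m,2\delta m-1]$ with $b_{r_0}\le1/(\delta m)$, and hence $d_{r_0}\le2/\delta$. Moreover, $\kappa_r\le81/(\delta m)\le\frac12$ for $r\ge r_0$. By~\eqref{eq:recursion}, $d_r\le d\defeq(2/\delta)\exp(162/\delta)$ for all $r\in[r_0,m-1]$ with $a_r>0$. Put $D\defeq2d$. For $D\le s\le m-r_0$ we obtain
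\[
 \alpha(s-1)\ge(1-d/s)\,\alpha(s)\ge(1-1/s)^D\alpha(s).
\]
Both assertions follow, since $\alpha(m-r_0)\ge\frac12$ and $m-r_0\ge m/2$.
\end{proof}

\section{Reflections and polynomial vectors}\label{sec:polynomial}

A \emph{frame} is a finite family $\ff=(f_1,\dots,f_l)$ of pairwise orthogonal projections. The commuting involutions $\pi(s_{f_x})$ decompose $H$ into joint eigenspaces, each labelled by the set of those $x$ for which the eigenvalue is $-1$. The operator
\[
 N(\ff)\defeq\sum\nolimits_x\tfrac12\bigl(1-\pi(s_{f_x})\bigr)
\]
records the size of the label. Let $Z_n(\ff)$ be its spectral projection for $[0,n]$, and put
\[
 \omega_n(\xi)\defeq\sup\nolimits_{\ff}\|\xi-Z_n(\ff)\xi\|.
\]
Each $\omega_n$ is a continuous $G$-invariant seminorm on $H$.

\begin{lem}\label{lem:tight}
For every $\xi\in H$, we have $\omega_n(\xi)\to0$ as $n\to\infty$.
\end{lem}

\begin{proof}
Given a frame $\ff$ and $\delta\in(0,\frac12)$, let $u$ be the random product in which each $s_{f_x}$ appears independently with probability $\delta$. Then $\E\rk(1-u)\le\delta$ and $\E\pi(u)=(1-2\delta)^{N(\ff)}$. Let $\epsilon>0$. By continuity and Markov's inequality, there is $\delta$ such that $\|\xi-\E\pi(u)\xi\|\le\epsilon$ for all frames. If $(1-2\delta)^n\le\frac12$, then $\omega_n(\xi)\le2\epsilon$.
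\end{proof}

For the rest of this section, assume that $H\ne0$ and that $\pi$ has no non-zero invariant vector. A frame $(f_1,\dots,f_l)$ is called \emph{$e$-flat} if $ef_xe=e/l$ for all $x$. The point of the next statement is that $n$ does not depend on $l$.

\begin{prop}\label{prop:local}
There is $n\in\N$ such that, for every power $l$ of $4$, there exist a projection $e\neq0$ with $1/\rk(e)$ an integer at least $l^2$, an $e$-flat frame $\ff$ of length $l$, and a $G_{1-e}$-fixed unit vector $\eta'$ with $\|\eta'-Z_n(\ff)\eta'\|\le\frac12$.
\end{prop}

\begin{proof}
Fix a unit vector $\xi$, and take $D$ from Lemma~\ref{lem:decay}. We choose constants in the following order. Let $\gamma\defeq2^{-D-2}$, take $\nu\in\N$ with $2^{-\nu}\le\gamma/2$, and put $\beta\defeq\gamma/(2\nu)$ and $\epsilon\defeq\sqrt\beta/100$. Let
\[
 z\defeq\epsilon/\sqrt\nu,\qquad\Lambda\defeq(z(1-z))^{-\nu/2}.
\]
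Take an integer $k\ge3$ with $9\Lambda/\sqrt k\le\epsilon$, and put $c\defeq(\gamma k^{-D}/2)^{1/2}$. Finally, Lemma~\ref{lem:tight} provides $n$ with $\Lambda\,\omega_n(\xi)/c\le\epsilon$.

Now let $l$ be given. Let $s$ be a sufficiently large multiple of $\nu!\,l$, put $m\defeq ks$, and fix orthogonal projections $e_1,\dots,e_m$ of rank $1/m$.

\emph{Step 1: a vector fixed by a large corner.} Choose an $s$-element set $S\subseteq[m]$, and then a subset $I\subseteq S$, uniformly at random. Since $|I|\ge s/2$ with probability at least $\frac12$, Lemma~\ref{lem:decay} gives $\E\|P_I\xi\|^2\ge2\gamma\alpha(s)$. So we may fix $S$ such that
\[
 \|P_S\xi\|^2\ge\E_{I\subseteq S}\|P_I\xi\|^2\ge\gamma\|P_S\xi\|^2+\gamma\alpha(s).
\]
Then $\|P_S\xi\|\ge c$, and $\eta\defeq P_S\xi/\|P_S\xi\|$ satisfies $\E_{I\subseteq S}\|P_I\eta\|^2\ge\gamma$.

\emph{Step 2: an orthogonal decomposition.} Partition $[m]$ into $k$-element sets $C_i$, $i\in S$, with $i\in C_i$. The projections $Q_{C_i}$ commute. For $I,J\subseteq S$, put
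\[
 \Pi_I\defeq\prod\nolimits_{i\in S\setminus I}Q_{C_i},\qquad\eta_J\defeq\prod\nolimits_{i\in J}(1-Q_{C_i})\,\Pi_J\eta.
\]
The $\eta_J$ are pairwise orthogonal, and $\Pi_I\eta=\sum_{J\subseteq I}\eta_J$. The range of $\Pi_I$ is the fixed space of the group $\prod_{i\in S\setminus I}G_{e_{C_i}}\subseteq G_{1-e_I}$. This group contains a copy of $\Sym(k)$ as in Lemma~\ref{lem:average}, with $h=1-e_I$ and $p_1=e_{S\setminus I}$. Hence
\begin{equation}\label{eq:compare}
 P_I\le\Pi_I\qquad\text{and}\qquad\|(\Pi_I-P_I)P_S\|\le9/\sqrt k.
\end{equation}
In particular, $\sum_J2^{-|J|}\|\eta_J\|^2=\E_{I\subseteq S}\|\Pi_I\eta\|^2\ge\gamma$. So there is $t<\nu$ with $\sum_{|J|=t}\|\eta_J\|^2\ge\beta$.

We claim that every operator $X$ with $\|X\|\le1$ satisfies
\begin{equation}\label{eq:transfer}
 \Bigl(\sum\nolimits_{|J|=t}\|X\eta_J\|^2\Bigr)^{1/2}\le\epsilon+\Lambda\max\nolimits_{I\subseteq S}\|X\Pi_I\eta\|.
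\end{equation}
To see this, we use the Hoeffding expansion. Let $(\chi_i)_{i\in S}$ be independent $\{0,1\}$-valued variables of mean $z$, and let $I\defeq\{i\mid\chi_i=1\}$. Then
\[
 \Pi_I\eta=\sum\nolimits_J\prod\nolimits_{i\in J}(\chi_i-z)\,\zeta_J,\qquad\text{where }\zeta_J\defeq\sum\nolimits_{J'\supseteq J}z^{|J'\setminus J|}\eta_{J'}.
\]
Thus $\sum_J(z(1-z))^{|J|}\|X\zeta_J\|^2=\E\|X\Pi_I\eta\|^2$. Furthermore, since $\binom{t+j}{t}\le\nu^j$,
\[
 \sum\nolimits_{|J|=t}\|\zeta_J-\eta_J\|^2=\sum\nolimits_{|J'|>t}\tbinom{|J'|}{t}z^{2(|J'|-t)}\|\eta_{J'}\|^2\le\nu z^2=\epsilon^2.
\]
These two facts imply~\eqref{eq:transfer}.

\emph{Step 3: localization.} Put $\eta_J'\defeq P_J\eta_J$. As $\Pi_J\eta_J=\eta_J$, it follows from~\eqref{eq:compare} that
\[
 \|\eta_J-\eta'_J\|\le\|(1-P_S)\eta_J\|+9\|\eta_J\|/\sqrt k.
\]
Also by~\eqref{eq:compare}, $\|(1-P_S)\Pi_I\eta\|\le9/\sqrt k$ for all $I\subseteq S$. So~\eqref{eq:transfer} with $X=1-P_S$ gives
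\begin{equation}\label{eq:near}
 \Bigl(\sum\nolimits_{|J|=t}\|\eta_J-\eta_J'\|^2\Bigr)^{1/2}\le3\epsilon.
\end{equation}
In particular $t\ge1$, for otherwise $\eta'_\emptyset$ would be a non-zero invariant vector. Next, $\Pi_IP_S\xi$ lies in the closed convex hull of $\pi(G)\xi$, whence $\omega_n(\Pi_I\eta)\le\omega_n(\xi)/c$. By~\eqref{eq:transfer} and~\eqref{eq:near}, every frame $\ff$ satisfies
\begin{equation}\label{eq:low}
 \Bigl(\sum\nolimits_{|J|=t}\|\eta'_J-Z_n(\ff)\eta_J'\|^2\Bigr)^{1/2}\le5\epsilon.
\end{equation}

\emph{Step 4: a flat frame.} Partition $[m]$ into cells of size $l$, and let $\mathcal J$ consist of the $t$-element subsets of $S$ that meet each cell at most once. For a random partition, a given set fails this condition with probability at most $\nu^2l/m\le\frac12$. So we may assume that $\sum_{J\in\mathcal J}\|\eta_J\|^2\ge\beta/2$. By~\eqref{eq:near}, $(\sum_{J\in\mathcal J}\|\eta'_J\|^2)^{1/2}\ge60\epsilon$.

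Write $e_i=v_iv_i^*$ for an $e_1$-orthonormal family $(v_i)$. As $l$ is a power of $4$, there is a rational orthogonal $l\times l$ matrix $(c_{ix})$ with all entries $\pm l^{-1/2}$. For each cell $C$, index the rows of this matrix by $C$ and put $w_{C,x}\defeq\sum_{i\in C}c_{ix}v_i$. The projections $f_x\defeq\sum_Cw_{C,x}w_{C,x}^*$ form a frame $\ff$, which is $e_J$-flat for every $J\in\mathcal J$. By~\eqref{eq:low}, there is $J\in\mathcal J$ with $\|\eta'_J-Z_n(\ff)\eta'_J\|<\frac12\|\eta'_J\|$. Take $e\defeq e_J$ and $\eta'\defeq\eta_J'/\|\eta_J'\|$. By the choice of $s$, the number $1/\rk(e)=m/t$ is an integer at least $l^2$.
\end{proof}

We now pass from approximate to exact information. If $\eta$ is fixed by $G_{1-e}$ and $x\in Re$ satisfies $x^*x=e$, we write $\eta[x]\defeq\pi(u)\eta$, where $u\in G$ is any element with $ue=x$. Such a $u$ exists by Lemma~\ref{lem:witt}, and $\eta[x]$ does not depend on it. Note that $\pi(w)\eta[x]=\eta[wx]$ for $w\in G$.

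\begin{prop}\label{prop:exact}
There exist $n\in\N$, a power $l\ge102(n+1)^2$ of $4$, a projection $e\neq0$ with $1/\rk(e)$ an integer at least $l^2$, and a $G_{1-e}$-fixed vector $\eta\ne0$ such that, for every $e$-orthonormal family $y_1,\dots,y_l$, the function
\begin{equation}\label{eq:cube}
 \{\pm1\}^l\longrightarrow H,\qquad(\epsilon_x)\longmapsto\eta\Bigl[l^{-1/2}\sum\nolimits_x\epsilon_xy_x\Bigr]
\end{equation}
is a polynomial of degree at most $n$.
\end{prop}

\begin{proof}
Take $n$ from Proposition~\ref{prop:local}, fix $l$ as in the statement, and take the corresponding $e$. Let $Q\defeq Q_{1-e}$.

Let $\ff$ be an $e$-flat frame of length $l$. The elements $y_x\defeq l^{1/2}f_xe$ are $e$-orthonormal, and properness gives $l^{-1/2}\sum y_x=e$. For $\eta\in QH$, the Fourier coefficients of~\eqref{eq:cube} for this family are the components of $\eta$ in the joint eigenspaces of $\ff$. By Lemma~\ref{lem:witt}, any two $e$-orthonormal families of length $l$ differ by an element of $G$, and this element lies in $G_{1-e}$ if both families come from flat frames. Two things follow. First, the operator $A\defeq QZ_n(\ff)|_{QH}$ does not depend on the flat frame $\ff$, so $\|A\|\ge\frac34$ by Proposition~\ref{prop:local}. Second, any non-zero $\eta\in QH$ with $A\eta=\eta$ has the required property. It therefore suffices to prove that
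\begin{equation}\label{eq:gap}
 A-A^2\le\tfrac12(1-A),
\end{equation}
for then the spectrum of $A$ lies in $[0,\frac12]\cup\{1\}$, and $1$ is an eigenvalue.

By Lemma~\ref{lem:witt}, there is an $e$-orthonormal family $(v_{xy})_{x,y\in[l]}$ with $l^{-1}\sum v_{xy}=e$. The row sums and the column sums of the projections $v_{xy}v_{xy}^*$ form two $e$-flat frames $\ff$ and $\ff'$. Put $Z\defeq Z_n(\ff)$ and $Z'\defeq Z_n(\ff')$. The associated orthonormal families are $r_x\defeq l^{-1/2}\sum_yv_{xy}$ and $r'_y\defeq l^{-1/2}\sum_xv_{xy}$. The projections $g\defeq\sum r_xr_x^*$ and $g'\defeq\sum r_y'r_y'^*$ satisfy $gg'=e$. So $g-e$ and $g'-e$ are orthogonal subprojections of $1-e$, each of rank $(l-1)\rk(e)$. Let $\eta\in QH$. The vector $Z\eta$ is a linear combination of vectors $\eta[x]$ with $x\in gR$, so it is fixed by $G_{1-g}$. Likewise, $Z'\eta$ is fixed by $G_{1-g'}$. By Lemma~\ref{lem:two},
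\begin{equation}\label{eq:rowcol}
 \|(1-Q)Z\eta\|\le2\|(Z-Z')\eta\|.
\end{equation}

Decompose $\eta=\sum_{J\subseteq[l]^2}\eta^J$ along the joint eigenspaces of the frame $(v_{xy}v_{xy}^*)$. The permutations of the $v_{xy}$ are implemented by elements of $G_{1-e}$, so $\|\eta^J\|$ depends only on $|J|$. The projection $Z$ retains the $\eta^J$ for which at most $n$ rows meet $J$ in an odd number of points, and $Z'$ does the same for columns. As $l$ is even, both retain all $J$ with $|J|\le n$ or $|J|\ge l^2-n$.

Let $n<j<l^2-n$. We claim that a uniformly random $j$-element set has at most $n$ odd rows with probability at most $\rho\defeq6(n+1)^2/l\le\frac1{17}$. Passing to complements, assume $j\le l^2/2$. Draw the points one by one, and condition on all but the last $n+1$. If there are then more than $2n+1$ odd rows, more than $n$ remain at the end. Otherwise, with probability at least $1-2(n+1)(3n+1)/l\ge1-\rho$, the last $n+1$ points fall into distinct rows that were even, which again leaves more than $n$ odd rows. This proves the claim, and the same holds for columns.

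Let $\mu$ be the sum of $\|\eta^J\|^2$ over $n<|J|<l^2-n$. By the claim, $\|(Z-Z')\eta\|^2\le2\rho\mu$ and $\|(1-Z)\eta\|^2\ge(1-\rho)\mu$. With~\eqref{eq:rowcol}, we get
\[
 \langle(A-A^2)\eta,\eta\rangle=\|(1-Q)Z\eta\|^2\le\tfrac{8\rho}{1-\rho}\|(1-Z)\eta\|^2\le\tfrac12\langle(1-A)\eta,\eta\rangle,
\]
which is~\eqref{eq:gap}.
\end{proof}

Let $e$ be a projection and $n\ge1$. Call a map $\Phi$ from $e$-orthonormal $n$-tuples to $H$ \emph{admissible} if $\pi(u)\Phi(x_1,\dots,x_n)=\Phi(ux_1,\dots,ux_n)$ for all $u\in G$ and, in each of the $n$ arguments,
\begin{equation}\label{eq:linear}
 \Phi\bigl(\dots,\tfrac12(y_1+y_2+y_3+y_4),\dots\bigr)=\tfrac12\sum\nolimits_{i=1}^4\Phi(\dots,y_i,\dots)
\end{equation}
whenever $y_1,\dots,y_4$ and the other $n-1$ arguments together form an $e$-orthonormal family.

\begin{lem}\label{lem:leading}
There exist integers $n\ge1$ and $m\ge2n+6$, a projection $e$ of rank $1/m$, and a non-zero admissible map on $e$-orthonormal $n$-tuples that is symmetric in its arguments.
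\end{lem}

\begin{proof}
Take $l$, $e$ and $\eta$ from Proposition~\ref{prop:exact}, and let $m\defeq1/\rk(e)$. By Lemma~\ref{lem:witt}, the degree of~\eqref{eq:cube} is the same for all orthonormal families. We now let $n$ denote this degree. Let $\Phi(y_1,\dots,y_l)$ be the coefficient of $\epsilon_1\cdots\epsilon_n$. It is equivariant. It is non-zero, because permutations of the family are implemented by elements of $G$.

We show that $\Phi(y_1,\dots,y_l)$ is fixed by $G_h$, where $h\defeq1-\sum_{j\le n}y_jy_j^*$. Since the degree is $n$, for every choice of signs in $w=\sum_{j>n}\pm y_j$ we have
\[
 \Phi(y_1,\dots,y_l)=\E\,\epsilon_1\cdots\epsilon_n\,\eta\Bigl[l^{-1/2}\Bigl(\sum\nolimits_{j\le n}\epsilon_jy_j+w\Bigr)\Bigr],
\]
where the mean is over $\epsilon_1,\dots,\epsilon_n$. So this vector is fixed by $G_{h-\LP(w)}$. Let $q\defeq l-n$ and $w\defeq\sum_{j>n}y_j$. If $q$ is even, some signed sum $w'$ satisfies $w^*w'=0$, and Lemma~\ref{lem:two} gives the assertion. If $q$ is odd, choose a signed sum $w'$ with $w^*w'=e$, and indices $a,b>n$ at which $w'$ has opposite signs. Extend $y_1,\dots,y_l$ by $z_1,\dots,z_{q+1}$ to a larger orthonormal family, and put
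\[
 w''\defeq\tfrac12(y_a+y_b+z_1+z_2)+z_3+\dots+z_{q+1}.
\]
Then $w''^*w''=qe$, $w^*w''=e$ and $w'^*w''=0$. By Lemma~\ref{lem:witt}, some element of $G_{h-\LP(w)}$ carries $w'$ to $w''$. So our vector is fixed by both $G_{h-\LP(w')}$ and $G_{h-\LP(w'')}$, and Lemma~\ref{lem:two} applies again.

It follows that $n\ge1$, as $\pi$ has no non-zero invariant vector. It also follows, by Lemma~\ref{lem:witt}, that $\Phi$ depends only on its first $n$ arguments. It is symmetric in them by construction.

It remains to verify~\eqref{eq:linear} in the first argument. Extend the orthonormal family $y_1,\dots,y_4,x_2,\dots,x_n$ to one of length $l$, and let $w$ be the sum of the new members. For $a\in\sum_i\Q y_i$ with $a^*a=4e$, put
\[
 \psi(a)\defeq\E\,\epsilon_1\cdots\epsilon_n\,\eta\bigl[l^{-1/2}(\epsilon_1a+\epsilon_2x_2+\dots+\epsilon_nx_n+w)\bigr].
\]
Abbreviate $\Phi(y)\defeq\Phi(y,x_2,\dots,x_n)$. The degree bound gives $\psi(\sum_i\pm y_i)=\sum_i\pm\Phi(y_i)$ for all signs. The same holds with the $y_i$ replaced by the orthonormal elements
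\begin{align*}
 y_1'&\defeq\tfrac12(y_1+y_2+y_3+y_4),&y_2'&\defeq\tfrac12(y_1+y_2-y_3-y_4),\\
 y_3'&\defeq\tfrac12(y_1-y_2+y_3-y_4),&y_4'&\defeq\tfrac12(y_1-y_2-y_3+y_4).
\end{align*}
Each $a_i\defeq y_1+y_2+y_3+y_4-2y_i$ is a signed sum in both families, and $\sum_ia_i=2\sum_iy_i=4y_1'$. Computing $\sum_i\psi(a_i)$ in the two ways yields $2\sum_i\Phi(y_i)=4\Phi(y_1')$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We now prove Theorem~\ref{thm:main} and deduce its three corollaries.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Tensor representations are continuous by Lemma~\ref{lem:finite}, and the last assertion is Proposition~\ref{prop:automatic}. By Zorn's lemma, it remains to show that every continuous representation $\pi$ on a space $H\neq0$ has a non-zero subrepresentation that is contained in a tensor representation. We may assume that $\pi$ has no non-zero invariant vector. Take $n$, $m$, $e$ and a map $\Phi$ from Lemma~\ref{lem:leading}.

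Fix an $e$-orthonormal family $v_1,\dots,v_m$ and put $B\defeq eR_be$. Using the entries $a_{ij}\defeq v_i^*av_j$, we identify $R_b$ with $\M_m(B)$. Smaller matrices are placed in the upper left corner. Let $K$ be the fixed space of $G_{1-p}$, where $p\defeq\sum_{j\le n}v_jv_j^*$. For an $e$-orthonormal tuple $X=(x_1,\dots,x_n)$, define an isometry
\[
 T(X)\defeq\pi(u)|_K\colon K\longrightarrow H,\qquad\text{where }u\in G\text{ and }uv_j=x_j\text{ for }j\le n.
\]
Let $L$ be the closed subspace of those $\zeta\in K$ for which $X\mapsto T(X)\zeta$ is admissible. It contains $\eta\defeq\Phi(v_1,\dots,v_n)\ne0$. Regard the group $\U(eRe)^n\rtimes\Sym(n)$ of monomial unitary $n\times n$ matrices as a subgroup of $G_p$. It preserves $K$ and permutes the relations~\eqref{eq:linear}, so it preserves $L$. The vector $\eta$ is fixed by $\Sym(n)$.

\emph{Step 1: a multilinear function.} Let $P_L$ be the projection onto $L$. By Lemma~\ref{lem:witt}, the operator $P_LT(Y)^*T(X)|_L$ depends only on the matrix $a=(y_i^*x_j)_{i,j\le n}$. Denote it by $F(a)$. By Lemma~\ref{lem:bounded}, the matrices arising in this way are precisely the contractions in $\M_n(B)$. Clearly $F(a^*)=F(a)^*$, and $F(w)=\pi(w)|_L$ for every monomial unitary $w$.

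Consider an $n\times(n+3)$ contraction, and single out four of its columns $b_1,\dots,b_4$. By Lemma~\ref{lem:bounded}(ii), it forms the top $n$ rows of an $e$-orthonormal family of length $n+3$. So~\eqref{eq:linear} gives
\begin{equation}\label{eq:columns}
 F\bigl(\dots,\tfrac12(b_1+b_2+b_3+b_4),\dots\bigr)=\tfrac12\sum\nolimits_iF(\dots,b_i,\dots),
\end{equation}
where the dots stand for the other $n-1$ columns. Taking all $b_i=0$ shows that $F$ vanishes on matrices with a zero column. Taking $b_2=b_3=b_4=0$ then shows that halving a column halves $F$. We may thus extend $F$ to all of $\M_n(B)$ by putting $F(a)\defeq2^{kn}F(2^{-k}a)$ for large $k$. Then~\eqref{eq:columns} holds without restriction, so $F$ is additive, and hence $\Q$-linear, in each column. By taking adjoints, the same is true in each row.

\emph{Step 2: representations of the ring.} For $j\le n$ and $b\in B$, let $\theta_j(b)$ be the value of $F$ at the diagonal matrix with $b$ in position $j$ and $1$ elsewhere. The map $\theta_j\colon B\to\mathcal B(L)$ is $\Q$-linear and preserves $*$. On $\U(eRe)$ it is the continuous representation obtained by restricting $\pi$. Since $\U(eRe)$ spans $B$ by Lemma~\ref{lem:bounded}, the $\theta_j$ are commuting unital $*$-homomorphisms. They are finite representations by Lemma~\ref{lem:finite}, applied to $eRe$.

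Expand $F(a)$ by linearity in the columns. The terms with a zero row vanish, so only monomial matrices remain, and we obtain
\begin{equation}\label{eq:permanent}
 F(a)=\sum\nolimits_{\sigma\in\Sym(n)}\pi(\sigma)\,\theta_1(a_{\sigma(1)1})\cdots\theta_n(a_{\sigma(n)n}).
\end{equation}
Indeed, the formula for each monomial term is true for unitary entries, and it extends by multilinearity.

\emph{Step 3: the embedding.} Let $\delta_1,\dots,\delta_m$ be the standard basis of $\C^m$, and let $E^{(j)}_{ii'}$ denote the matrix units acting on the $j$th factor of $(\C^m)^{\otimes n}$. On $(\C^m)^{\otimes n}\otimes L$ define
\[
 \Theta_j(a)\defeq\sum\nolimits_{i,i'\le m}E^{(j)}_{ii'}\otimes\theta_j(a_{ii'})\qquad(a\in R_b).
\]
These are commuting finite representations of $R_b$, because $\Theta_j(R_b)''\cong\M_m(\theta_j(B)'')$. Let $\Theta$ be the associated tensor representation of $G$, and put $\zeta_\sigma\defeq\delta_{\sigma(1)}\otimes\dots\otimes\delta_{\sigma(n)}\otimes\eta$. As $\eta$ is fixed by $\Sym(n)$, equation~\eqref{eq:permanent} yields
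\[
 \langle\pi(u)\eta,\eta\rangle=\langle F(pup)\eta,\eta\rangle=\sum\nolimits_\sigma\langle\Theta(u)\zeta_{\mathrm{id}},\zeta_\sigma\rangle\qquad(u\in G).
\]
Replace $u$ by $u\sigma'$ and average over $\sigma'\in\Sym(n)$, noting that $\Theta(\sigma')\zeta_{\mathrm{id}}=\zeta_{\sigma'}$. This gives
\[
 \langle\pi(u)\eta,\eta\rangle=\langle\Theta(u)\zeta,\zeta\rangle,\qquad\text{where }\zeta\defeq(n!)^{-1/2}\sum\nolimits_\sigma\zeta_\sigma.
\]
So the subrepresentation of $\pi$ generated by $\eta$ is equivalent to the subrepresentation of $\Theta$ generated by $\zeta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:reconstruction}]
A homomorphism $\theta$ as in (i) is continuous on $G$ by Lemma~\ref{lem:finite}, and $\theta(-1)\ne1$. This proves both ``if'' parts. The converse in (i) is immediate from Theorem~\ref{thm:main}.

Suppose that $G$ has a faithful continuous representation. Let $\theta$ be the direct sum of all the finite representations that Theorem~\ref{thm:main} provides for it. Then $\theta$ is finite and injective on $G$. Assume that $\ker\theta\ne0$. Passing to a matrix entry, we find $0\ne b\in(1-e)R_be$ with $\theta(b)=0$, where $\rk(e)=\frac12$. Put $x\defeq b-b^*\neq0$. Since $(1+x)^*(1+x)=1+x^*x$, Lemma~\ref{lem:bounded}(i) shows that $1+x$ has zero right annihilator, so it is invertible in $R$. The unitary $u\defeq(1-x)(1+x)^{-1}\ne1$ satisfies $1-u=x(1+u)\in\ker\theta$, a contradiction.

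An injective $*$-homomorphism preserves and reflects the relation $pq=p$, and it preserves complements. By Lemma~\ref{lem:finite} it preserves dimension. It therefore preserves orthogonal suprema, as $\rk$ and $\ctr$ are completely additive.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:factor} and~\ref{cor:aw}]
Let $M$ be an $AW^*$-factor of type $\mathrm{II}_1$. Its regular ring $R$ has the same projections and unitaries as $M$, and $R_b=M$; see~\cite[Chapter~8]{Berberian}. Projections of equal dimension in $M$ are unitarily conjugate, so $R$ is a homogeneous continuous $*$-ring.

A finite representation $\theta$ of $M$ is positive, hence contractive, hence $\R$-linear. On the two eigenspaces of $\theta(i1)$ it is linear and conjugate-linear, respectively. These eigenspaces reduce every representation commuting with $\theta$. By Lemma~\ref{lem:finite}, $\theta$ is completely additive on projections, so it is normal if $M$ is a von Neumann algebra. Theorem~\ref{thm:main} thus gives (i)$\Rightarrow$(iii) in Corollary~\ref{cor:factor}, as well as the statement on separable spaces. The implication (iii)$\Rightarrow$(ii) is clear, and (ii)$\Rightarrow$(i) follows from $\|1-u\|_2^2\le4\rk(1-u)$.

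In particular, $\U(M)$ is not exotic if $M$ is a von Neumann algebra. Conversely, if $\U(M)$ is not exotic, then $M$ has a non-zero linear or conjugate-linear finite representation, and hence a tracial state. This state agrees with $\rk$ on projections, so it is faithful. By a theorem of Wright~\cite{Wright}, an $AW^*$-factor of type $\mathrm{II}_1$ with a faithful state is a von Neumann algebra.
\end{proof}

\begin{remark}
Corollary~\ref{cor:reconstruction} makes no claim about meets of non-commuting projections. These are preserved if $R$ has spectral projections, in the sense that each self-adjoint $a$ has a projection $r$ in its bicommutant with $ra\le0\le(1-r)a$. Indeed, let $a\defeq(1-p)+(1-q)$, and let $r_j$ be such a projection for $a-1/j$. Then $\theta(p)\wedge\theta(q)\le\theta(r_j)$ for all $j$. The $r_j$ commute, so Lemma~\ref{lem:finite} gives $\theta(p)\wedge\theta(q)\le\theta(r)$ for $r\defeq\bigwedge_jr_j$. Since $0\le rar\le1/j$ for all $j$, we have $\theta(rar)=0$. Injectivity gives $rar=0$, that is, $r\le p\wedge q$. So in this case $\theta$ is an embedding of ortholattices.
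\end{remark}

\begin{remark}\label{rem:examples}
The two conditions in Corollary~\ref{cor:reconstruction} differ. Let $R$ be the rank-metric ultraproduct of the rings $\M_{2j}(\R)$ with transposition. Then $R_b$ maps to their tracial ultraproduct. The unitary $u\ne1$ represented by direct sums of planar rotations through the angle $1/j$ satisfies $(1-u)^*(1-u)\le1/k$ for all $k$. It therefore acts trivially in every continuous unitary representation.

Without homogeneity, Corollary~\ref{cor:reconstruction}(i) fails. Let $K\defeq\mathbb F_3(x_1,x_2,\dots)$ carry a valuation for which the values of the $x_i$ form a basis of the value group. The diagonal entries of the form $\langle1,x_1\rangle\otimes\dots\otimes\langle1,x_j\rangle$ have distinct values modulo $2$. So these forms are anisotropic, and they define a proper involution on the rank completion $R$ of $\lim_j\M_{2^j}(K)$. An isometry $u$ acts on the associated graded space by a diagonal sign matrix with at most $\operatorname{rank}(1-u)$ negative entries. By Witt's theorem such isometries are dense in $\U(R)$. We thus obtain a non-trivial continuous action of $\U(R)$ on $L^2[0,1]$ by multiplication operators, although $R$ has characteristic $3$.
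\end{remark}

\section{A question about the hyperfinite factor}\label{sec:question}

By Corollary~\ref{cor:factor}, the rank topology and the strong topology on the unitary group of a $\mathrm{II}_1$ factor have the same unitary representations. We do not know to what extent their actions on compact spaces agree. For the hyperfinite factor, the unitary group is extremely amenable in the strong topology~\cite{GP}. The known obstruction to amenability in the rank topology~\cite{Schneider} concerns von Neumann algebras of groups that are not inner amenable, and it does not apply here.

\begin{problem}
Is the unitary group of the hyperfinite $\mathrm{II}_1$ factor amenable in the rank topology?
\end{problem}

\end{document}
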